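\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{a4,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{fact}[theo]{Fact}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}{\par\medskip\noindent{\em Proof. }}{\hfill$\square$\par\medskip}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\HH{\mathbb H^3}
\def\NN{\mathcal N}
\def\EE{\mathcal E}
\def\RR{\mathcal R}
\def\TT{\mathcal T}
\def\PP{\mathcal P}
\def\FF{\mathcal F}
\def\eps{\varepsilon}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Failure of measure rigidity for unipotent flows on cyclic covers of closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
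\maketitle

\begin{abstract}
We consider the one-parameter unipotent flow on the frame bundle of an infinite cyclic cover of a closed hyperbolic $3$-manifold. We prove that Ratner's measure classification fails for Radon measures on every such cover: there are conservative ergodic invariant Radon measures whose class is preserved by the flow only. In fact, every minimal homeomorphism of the Cantor set is, away from one point, the first return map to a compact cross-section of a minimal set of Hausdorff dimension one. The same holds for every regular cover, other than the universal cover, whose deck group maps onto $\Z$.
\end{abstract}

\section{Introduction}

Ratner \cite{Ratner} proved that on the quotient of a Lie group by a discrete subgroup, every ergodic invariant probability measure of a unipotent flow is homogeneous.

For infinite Radon measures, the best understood geometrically infinite spaces are the regular covers of closed hyperbolic manifolds. On abelian covers of closed surfaces, Babillot and Ledrappier \cite{BL} constructed a family of ergodic measures for the horocycle flow, and Sarig \cite{Sarig1} showed that there are no others. This was extended to regular covers and to higher dimension in \cite{LS,Led}, and to frame bundles by Oh and Pan \cite{OP} and by Landesberg and Lindenstrauss \cite{LL}. On all these covers, an ergodic Radon measure invariant under the {\em whole horospherical group} is quasi-invariant under the geodesic flow.

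In dimension $3$ the horospherical group has dimension $2$. This leaves the problem of deciding whether the ergodic Radon measures of a {\em one-parameter} unipotent flow are rigid too. Must such a measure be carried by one orbit, or else be quasi-invariant under a larger group? We refer to the introduction of \cite{MO2} for the general classification problem beyond horospherical groups.

Several results pointed towards rigidity. Mohammadi and Oh proved that the Burger--Roblin measure of a convex cocompact $3$-manifold is ergodic for this flow when the critical exponent exceeds $1$ \cite{MO1}, and they obtained a classification on certain products \cite{MO2}. Pan \cite{Pan} classified the joinings of horocycle flows on $\Z$- and $\Z^2$-covers of closed surfaces. In the other direction, the work closest to ours is that of Dal'bo, Farre, Landesberg and Minsky \cite{DFLM}, who found conservative horocycle invariant measures that are singular with respect to the geodesic flow. Their surfaces are built for that purpose, and have injectivity radius tending to infinity. By \cite{LS}, their phenomenon cannot occur on a regular cover of a closed surface.

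We show here that in dimension $3$ rigidity fails on {\em every} infinite cyclic cover, and that the flow is as complicated as an arbitrary ergodic transformation.

We first fix the notation. Let $G=\PSL_2(\C)$, and let $\Gamma_0<G$ be a torsion-free cocompact lattice. Throughout the paper,
\begin{center}
{\em $\Gamma$ is a nontrivial normal subgroup of $\Gamma_0$ such that $\Gamma_0/\Gamma$ maps onto $\Z$.}
\end{center}
The frame bundle of $\Gamma\backslash\HH$ is $X=\Gamma\backslash G$. This setting includes all $\Z^d$-covers, $d\ge1$, and in particular the doubly degenerate manifolds which cyclically cover closed fibered hyperbolic manifolds. The {\em unipotent flow} is the right action on $X$ of
$$
U=\left\{u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\ t\in\R\right\}.
$$
Let $\NN$ be the normalizer of $U$ in $G$. It contains the geodesic flow and the horospherical group.

\begin{theo}\label{measure}
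There is a conservative ergodic $U$-invariant Radon measure $\mu\ne0$ on $X$ such that
\begin{enumerate}
\item the support of $\mu$ has Hausdorff dimension $1$, and is disjoint from its translate by any element of $\NN\setminus U$;
\item the only elements of $G$ preserving the measure class of $\mu$ are those of $U$;
\item $\mu(xL)=0$ for every $x\in X$ and every closed connected subgroup $L$ with $U\subset L\ne G$.
\end{enumerate}
Moreover, given any ergodic automorphism $S$ of a nonatomic standard probability space, $\mu$ can be chosen so that $(X,\mu,U)$ is isomorphic to a special flow over $S$.
\end{theo}

Thus a single algebraic flow, on a manifold of bounded geometry, has every such automorphism as a cross-section. We deduce this from a more general topological statement.

\begin{theo}\label{general}
Let $S$ be a minimal homeomorphism of a Cantor set $Y$, and let $y_*\in Y$. There is a topological embedding $\Psi:Y\to X$ with the following properties.
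\begin{enumerate}
\item For $y\ne y_*$, the first return of $(\Psi(y)u_t)_{t>0}$ to $\Psi(Y)$ exists and is $\Psi(Sy)$. The half-orbit $(\Psi(y_*)u_t)_{t>0}$ never returns, and tends to infinity.
\item The set $Z=\Psi(Y)U$ is closed and has Hausdorff dimension $1$, and every $U$-orbit of $Z$ is dense in $Z$.
\item $Zg\cap Z=\emptyset$ for every $g\notin U$ in the set $\EE=\NN\cdot\PSL_2(\R)\cdot\NN$.
\end{enumerate}
\end{theo}

The invariant Radon measures on $Z$ correspond linearly to the finite $S$-invariant measures (Proposition \ref{correspondence}). Downarowicz \cite{Dow} showed that every nonempty metrizable Choquet simplex is the set of invariant probability measures of some $S$. So each of these simplices is also a base of the cone of invariant Radon measures on some minimal set of the unipotent flow.

The proof has two main ingredients. We first show that the geodesic arcs which advance in a cyclic cover at almost maximal speed are subexponentially few. As a result, some horospheres meet compact sets so sparsely that most straight lines drawn on them, which are $U$-orbits, go to infinity. We then show that two such lines can be joined by a third one, {\em without creating any other visit to a given compact set}. This makes it possible to carry out cutting and stacking inside $X$ while keeping the measures locally finite.

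Section \ref{prelim} contains the preliminaries. The two ingredients occupy Sections \ref{counting} and \ref{gluing}, and the two theorems are proved in the last two sections.

\section{Preliminaries}\label{prelim}

\subsection*{Hyperbolic geometry}

The group $G$ acts on the upper half-space $\HH=\C\times\R_+^*$, with base point $o=(0,1)$ and boundary $\C\cup\{\infty\}$. We give $G$ a left-invariant Riemannian metric for which $g\mapsto go$ is $1$-Lipschitz, and $X$ the quotient metric. All distances are denoted by $d$. The compact sets
$$
K_R=\{\Gamma g,\ d(go,\Gamma o)\le R\}
$$
exhaust $X$, and $K_Rg\subset K_{R+1}$ when $d(g,e)\le1$.

Geodesics have unit speed, and $c^-,c^+$ are the endpoints of the geodesic $c$. For $\xi\in\partial\HH$, let $b_\xi$ be the Busemann function which vanishes at $o$ and tends to $-\infty$ along the rays towards $\xi$. Each nontrivial element of $\Gamma_0$ is loxodromic. The limit set of $\Gamma$ is nonempty and $\Gamma_0$-invariant, so it is the whole boundary, and every $\Gamma$-orbit in $\partial\HH$ is dense.

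\subsection*{Flows on the frame bundle}

We write elements of $G$ as matrices defined up to sign, and put
$$
n_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad
q(\alpha,\beta)=\begin{pmatrix}\alpha&0\\ \beta&\alpha^{-1}\end{pmatrix},
$$
$$
a_t=q(e^{t/2},0),\qquad m_\theta=q(e^{i\theta/2},0),\qquad n^-_w=q(1,w).
$$
Thus $u_t=n_t$, the ray $(ga_to)_{t\ge0}$ ends at $g\infty$, and $K_Rm_\theta=K_R$. Let $P$ be the upper triangular group. Then $\NN$ consists of the elements of $P$ whose diagonal entries have real squares. We have
\begin{equation}\label{conj}
a_{-t}\,q(\alpha,\beta)\,a_t=q(\alpha,e^t\beta),\qquad m_\theta n_z=n_{e^{i\theta}z}m_\theta,
\end{equation}
and, when $1+\alpha\beta z\ne0$,
\begin{equation}\label{commute}
q(\alpha,\beta)\,n_z=n_{z'}\;q\Big(\frac{\alpha}{1+\alpha\beta z},\beta\Big),
\qquad z'=\frac{\alpha^2z}{1+\alpha\beta z}.
\end{equation}

Given $T\ge1$, the elements of $G$ fixing $0$ and $T$ are
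$$
k_\lambda=q\big(\lambda,(\lambda-\lambda^{-1})/T\big),\qquad\lambda\in\C^*,
$$
and $k_\lambda k_{\lambda'}=k_{\lambda\lambda'}$. When $q(\alpha,\beta)=k_\lambda$ in (\ref{commute}), we get
\begin{equation}\label{pencil}
\alpha\beta=\frac{\lambda^2-1}{T},\qquad T-z'=\frac{T-z}{1+\alpha\beta z},\qquad
\frac{z'}{T-z'}=\lambda^2\frac{z}{T-z}.
\end{equation}

The flow $(a_t)$ is exponentially mixing on the compact space $\Gamma_0\backslash G$: for some $k$ and some $c>0$, the correlation at time $t$ of smooth functions $F_1,F_2$ for the Haar probability measure is $O(e^{-c|t|}\|F_1\|_{C^k}\|F_2\|_{C^k})$. See \cite[\S2.4]{KM}. We need only the following standard consequence.

\begin{fact}\label{dense}
There is $c_0\in(0,1)$ such that for all $g_1,g_2\in G$ and $r\ge1$, one can write $\gamma_1g_1n^-_w=g_2g_3$ with $\gamma_1\in\Gamma_0$, $|w|\le r$ and $d(g_3,e)=O(r^{-c_0})$. The implied constant depends only on $\Gamma_0$.
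\end{fact}

\begin{proof}
We may assume that $t=\log r$ is large. If $c_0$ is small, mixing applied to bump functions shows that $a_t$ sends some point of the ball of radius $r^{-c_0}$ about $\Gamma_0g_1a_{-t}$ into the ball of the same radius about $\Gamma_0g_2$. Write this point as $\Gamma_0g_1a_{-t}n^-_vp$ with $|v|\le1$, $p\in P$ and $d(p,e)=O(r^{-c_0})$. Its image is $\Gamma_0g_1n^-_{rv}(a_{-t}pa_t)$, and $d(a_{-t}pa_t,e)=O(r^{-c_0})$.
\end{proof}

\subsection*{Height and slack}

The next notions are those of the theory of best Lipschitz maps \cite{GK}. Farre, Landesberg and Minsky \cite{FLM1,FLM2} applied them to horospheres in cyclic covers, and the word {\em slack} is theirs.

Fix a nonzero homomorphism $\varphi:\Gamma_0\to\R$ which vanishes on $\Gamma$. Let $\ell(\gamma)$ be the translation length of $\gamma$. As $\Gamma_0$ is cocompact, $|\varphi|/\ell$ is bounded, and we scale $\varphi$ so that $\sup_{\gamma\ne e}\varphi(\gamma)/\ell(\gamma)=1$. Then $|\varphi(\gamma)|\le d(o,\gamma o)$. Hence the {\em height}
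$$
f(p)=\inf_{\gamma\in\Gamma_0}\big(\varphi(\gamma)+d(p,\gamma o)\big)
$$
is a finite $1$-Lipschitz function on $\HH$, with $f(o)=0$ and $f(\gamma p)=f(p)+\varphi(\gamma)$.

\begin{defi}
The {\em slack} of a geodesic $c$ on $[t,t']$ is $(t'-t)-\big(f(c(t'))-f(c(t))\big)$. A {\em leaf} is a complete geodesic with zero slack on every interval.
\end{defi}

Slack is nonnegative, additive and $\Gamma_0$-invariant. Leaves exist. Indeed, the segments of length $r$ of the axis of $\gamma$ have mean slack $r(1-\varphi(\gamma)/\ell(\gamma))$. So there are segments whose lengths tend to infinity and whose slacks tend to $0$. It remains to move their midpoints into a compact set by $\Gamma_0$ and to take a limit.

\section{Almost minimizing geodesics are rare}\label{counting}

\begin{prop}\label{count}
For every $\eps>0$ there is $\kappa=\kappa(\eps)\ge1$ such that, for all $t,\sigma\ge0$,
$$
\#\{\gamma\in\Gamma_0,\ d(o,\gamma o)\le t,\ \varphi(\gamma)\ge t-\sigma\}\le\kappa\,e^{\eps t+\kappa\sigma}.
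$$
\end{prop}

The leaves project to a geodesic lamination of $\Gamma_0\backslash\HH$. In dimension $3$ there are examples where the maximally stretched lamination is a union of closed geodesics \cite{Rudd}, but the structure theory available on surfaces is missing, as noted in \cite{FLM2}. We shall prove directly that the set of leaves has zero entropy.

Let $\FF\ni o$ be a bounded Borel set whose $\Gamma_0$-translates partition $\HH$, and let $D$ be its diameter. For a geodesic $c$, define $[c]_t\in\Gamma_0$ by $c(t)\in[c]_t\FF$. Put
$$
E_n=\{[c]_0^{-1}[c]_n,\ c\text{ a leaf}\},\qquad e_n=\#E_n .
$$
These sets are finite and $E_{n+m}\subset E_nE_m$. So $h=\lim\frac1n\log e_n$ exists.

\begin{lemm}\label{entropy}
We have $h=0$.
\end{lemm}

\begin{proof}
The distance between the two ends of a leaf will turn out to be a function of one end times a function of the other. If $h>0$, this relation holds almost exactly for all nine pairs formed from three negative and three positive ends, which is impossible on a $2$-sphere.

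In this proof, we identify $\partial\HH$ with the unit sphere of $T_o\HH=\R^3$, and $|\cdot|$ is the Euclidean norm. We use three standard facts. On the geodesic $(\xi,\eta)$, one has $b_\xi+b_\eta=2\log(|\xi-\eta|/2)$. The function $\xi\mapsto b_\xi(p)$ is Lipschitz, uniformly in $p\in\FF$. Finally, if $c(0),c'(0)\in\FF$ and $t\ge0$, then $d(c(t),c'(t))=O(1)$ if and only if $|c^+-c'^+|=O(e^{-t})$. Implied constants depend only on $\FF$ and $\Gamma_0$.

\medskip
$\bullet$ Let $\mathcal L$ be the set of leaves with $c(0)\in\FF$. Along $c\in\mathcal L$, the functions $b_{c^-}-f$ and $b_{c^+}+f$ have constant values $A(c)$ and $B(c)$. These are bounded on $\mathcal L$, and
\begin{equation}\label{product}
|c^--c^+|^2=4e^{A(c)}e^{B(c)}.
\end{equation}
For any $p\in\HH$ we have $f(p)\ge f(c(0))+t-d(p,c(t))$. Letting $t\to+\infty$ gives $b_{c^+}(p)+f(p)\ge B(c)$. Taking $p=c'(0)$ and exchanging the roles of $c$ and $c'$, we get $|B(c)-B(c')|=O(|c^+-c'^+|)$ for $c,c'\in\mathcal L$. In the same way, $|A(c)-A(c')|=O(|c^--c'^-|)$.

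\medskip
$\bullet$ Suppose that $h>0$. Let $n$ be large and $m=\lfloor n/10\rfloor$. Consider the bipartite graph with vertex sets $E_n^{-1}$ and $E_n$, whose edges are the pairs $([c]_{-n},[c]_n)$, $c\in\mathcal L$. Each element of $E_{2n}$ is $v^{-1}w$ for some edge $(v,w)$. So the edge density $\rho$ is at least $e_{2n}/e_n^2=e^{-o(n)}$.

For $v\in E_n^{-1}$, choose $c\in\mathcal L$ with $[c]_{-n}=v$, and put $\xi_v=c^-$, $\alpha_v=2e^{A(c)}$. For $w\in E_n$, choose $c\in\mathcal L$ with $[c]_n=w$, and put $\eta_w=c^+$, $\beta_w=2e^{B(c)}$. A leaf defining the edge $(v,w)$ has its ends within $O(e^{-n})$ of $\xi_v$ and $\eta_w$. By (\ref{product}) and the Lipschitz bounds,
\begin{equation}\label{rankone}
|\xi_v-\eta_w|^2=\alpha_v\beta_w+O(e^{-n})\qquad\text{for every edge }(v,w).
\end{equation}

\medskip
$\bullet$ Choose $v_1,v_2,v_3\in E_n^{-1}$ and $w_1,w_2,w_3\in E_n$ uniformly and independently. We use the convexity argument of \cite{KST}. By Jensen's inequality, $w_1$ is adjacent to all the $v_i$ with probability at least $\rho^3$. By Jensen's inequality again, all nine pairs $(v_i,w_j)$ are edges with probability at least $\rho^9=e^{-o(n)}$.

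On the other hand, fix $w$ and suppose that $|\eta_w-\eta_{w'}|\le e^{-m}$. The leaf $c'$ chosen for $w'$ is, at time $m$, within bounded distance of the leaf chosen for $w$. This leaves $O(1)$ possibilities for $[c']_m$, and $w'\in[c']_mE_{n-m}$. So there are $O(e_{n-m})$ such $w'$, and the same holds for negative ends. The probability that two of the $\xi_{v_i}$, or two of the $\eta_{w_j}$, are within $e^{-m}$ is thus $O(e_{n-m}/e_n)=e^{-hn/10+o(n)}$.

For large $n$ this is less than $\rho^9$. We obtain two $e^{-m}$-separated triples $(\xi_i)$ and $(\eta_j)$, and numbers $\alpha_i,\beta_j$, which satisfy (\ref{rankone}) for all $i,j$.

\medskip
$\bullet$ Let $M_1$ and $M_2$ be the $4\times3$ matrices with columns $(1,\xi_i)$ and $(1,-\eta_j)$. The entries of $2M_1^{\top}M_2$ are the numbers $|\xi_i-\eta_j|^2$. The triangle $\xi_1\xi_2\xi_3$ has circumradius at most $1$, hence area at least $e^{-3m}/4$. So the columns of $M_1$ span a parallelepiped of volume at least $e^{-3m}/2$. The singular values of $M_1$ are at most $\sqrt6$, and therefore all three are at least $e^{-3m}/12$. The same is true of $M_2$.

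The image of $M_1$ is a hyperplane of $\R^4$. Hence there is a unit vector $y\in\R^3$ satisfying the two linear conditions $M_2y\in M_1(\R^3)$ and $\sum\beta_jy_j=0$. The first gives $|M_1^{\top}M_2y|\ge e^{-6m}/144$. The second and (\ref{rankone}) give $|M_1^{\top}M_2y|=O(e^{-n})$. Since $6m\le3n/5$, this is a contradiction for large $n$.
\end{proof}

We can now prove Proposition \ref{count}.

\begin{proof}
For an integer $l\ge1$, let $E'_l$ be the set of the $[c]_0^{-1}[c]_l$, where $c$ is a geodesic staying within distance $1$ of some leaf during $[0,l]$. Then $\#E'_l\le C_1e_l$, with $C_1\ge1$ independent of $l$. By Lemma \ref{entropy}, we can fix $l$ such that $2C_1e_l\le e^{\eps l}$. By cocompactness, there is an integer $N\ge1$ such that any geodesic with slack at most $1/N$ on $[-Nl,Nl]$ stays within distance $1$ of a leaf during $[0,l]$. Otherwise, a sequence of counterexamples would subconverge, modulo $\Gamma_0$, to a leaf.

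Let $\gamma$ belong to the set to be counted, and let $c:[0,t']\to\HH$ be the segment from $o$ to $\gamma o$. Its slack is at most $\sigma$. With $k=\lfloor t'/l\rfloor$, write $\gamma=s_0\cdots s_k$, where $s_j=[c]_{jl}^{-1}[c]_{(j+1)l}$ for $j<k$ and $s_k=[c]_{kl}^{-1}\gamma$. All the $s_j$ lie in a fixed finite set, of cardinality $C_2$ depending on $l$.

Call $j$ exceptional if $[(j-N)l,(j+N)l]$ is not contained in $[0,t']$, or carries slack more than $1/N$. There are at most $2N+2N^2\sigma$ exceptional indices, and $s_j\in E'_l$ for the other ones. For given $k$, the number of possible $\gamma$ is therefore at most
$$
2^{k+1}(C_1e_l)^k\,C_2^{2N+2N^2\sigma}\le2e^{\eps lk}\,C_2^{2N+2N^2\sigma}.
$$
Summing over $k\le t/l$ gives the result.
\end{proof}

\section{Gluing divergent orbits}\label{gluing}

\subsection*{Admissible frames and good frames}

Fix a leaf, with positive end $\omega$. As in the proof of Lemma \ref{entropy}, $b_\omega+f$ is bounded below. Add a constant to $b_\omega$ to get a function $b_0\ge-f$, and put
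$$
b(p)=\inf_{\gamma\in\Gamma}b_0(\gamma p).
$$
This function is $\Gamma$-invariant and $1$-Lipschitz, and $b\ge-f$. Since $b$ is finite, no nontrivial element of $\Gamma$ fixes $\omega$.

For $x=\Gamma g\in X$, we measure the delay of the ray of $x$ by
$$
s(x,t)=t+b(ga_to),\qquad\sigma(x)=\sup_ts(x,t).
$$
The function $t\mapsto s(x,t)$ is nondecreasing and $2$-Lipschitz. By (\ref{conj}), with an absolute implied constant,
\begin{equation}\label{delay}
s(x\,q(\alpha,\beta),t)=s(x,t)+O(1)\qquad\text{if }\tfrac12\le|\alpha|\le2\text{ and }|\beta|\le e^{-t}.
\end{equation}
The visits of the horosphere of $x$ to $K_R$ are recorded by the set
$$
\RR_R(x)=\{z\in\C,\ xn_z\in K_R\}.
$$
Its real points are the visit times of the orbit $xU$. Note that $\RR_R(xm_\theta)=e^{-i\theta}\RR_R(x)$.

\begin{defi}
A frame $x\in X$ is {\em admissible} if $x=\Gamma g$ with $g\infty=\omega$. It is {\em good} if moreover, for all $R>0$ and $\eps\in(0,1)$, the set
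$$
\{z\in\RR_R(x),\ |\im z|\le|z|^{1-\eps}\}
$$
is bounded. A finite set $J$ of admissible frames is {\em independent} if $xg=x'$, with $x,x'\in J$ and $g\in\EE$, implies $g=e$.
\end{defi}

The admissible frames form one $P$-orbit. If $g\infty=\omega$, then $\sigma(\Gamma g)\le b_0(go)<\infty$. The $U$-orbit of a good frame tends to infinity in both directions.

\begin{lemm}\label{cover}
Let $x$ be admissible, $\sigma\ge\max(0,\sigma(x))$, $r\ge1$ and $\eps>0$. Then $\RR_R(x)\cap\{|z|\le r\}$ is covered by at most $C\,r^\eps e^{\kappa(\eps)\sigma}$ discs of radius $1$, where $C$ does not depend on $x$, $\sigma$ or $r$.
\end{lemm}

\begin{proof}
Let $x=\Gamma g$, $t=\log r$ and $p=ga_to$. Then $f(p)\ge-b(p)\ge t-\sigma$. Choose $\gamma_1\in\Gamma_0$ with $d(\gamma_1o,p)\le D$. If $|z|\le r$, then $d(p,gn_zo)\le t+1$. If moreover $d(gn_zo,\gamma o)\le R$ with $\gamma\in\Gamma$, then
$$
d(o,\gamma^{-1}\gamma_1o)\le t+R+D+1,\qquad\varphi(\gamma^{-1}\gamma_1)=f(\gamma_1o)\ge t-\sigma-D.
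$$
Proposition \ref{count} bounds the number of these $\gamma$. For each of them, the corresponding $z$ form a set of diameter bounded in terms of $R$.
\end{proof}

Most lines miss the far part of a sparse planar set. This principle also underlies the case of small critical exponent in \cite{MO1}.

\begin{lemm}\label{generic}
Let $x$ be admissible and let $J$ be independent, possibly empty. For almost every $\theta$, the frame $xm_\theta$ is good and not in $J$, and $J\cup\{xm_\theta\}$ is independent.
\end{lemm}

\begin{proof}
Fix $R$ and $\eps$. By Lemma \ref{cover}, $\RR_R(x)\cap\{2^j\le|z|\le2^{j+1}\}$ is covered by $O(2^{j\eps/2})$ unit discs. For each disc, the angles $\theta\in[0,2\pi]$ for which one of its points satisfies $|\im(e^{-i\theta}z)|\le|z|^{1-\eps}$ form a set of measure $O(2^{-j\eps})$. The Borel--Cantelli lemma, applied for countably many $R$ and $\eps$, shows that almost every $xm_\theta$ is good.

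An element of $\EE$ either lies in $\NN$, or has a nonzero lower left entry with real square. Let $x=\Gamma g$ and $x'=\Gamma g'\in J$, with $g\infty=g'\infty=\omega$. If $xm_\theta\in x'\EE$, then $g'^{-1}\gamma gm_\theta\in\EE$ for some $\gamma\in\Gamma$. For $\gamma=e$ this matrix is in $P$, and it is in $\NN$ for only countably many $\theta$. For $\gamma\ne e$, we have $\gamma\omega\ne\omega$, so its lower left entry is $e^{i\theta/2}$ times a nonzero constant. Again only countably many $\theta$ are concerned.

Finally, the nontrivial elements fixing $xm_\theta$ are the $m_{-\theta}g^{-1}\gamma gm_\theta$ with $\gamma\ne e$. Their lower left entries are $e^{i\theta}$ times nonzero constants, and we conclude in the same way.
\end{proof}

\subsection*{Two ways of using closed geodesics}

Since $\Gamma$ is normal in $\Gamma_0$, every point of $\HH$ is within bounded distance of the axis of an element of $\Gamma$ of bounded translation length. The technique of moving points near a horosphere by isometries whose axes pass near a ray appears in \cite{Sarig2}, \cite[\S4]{Schapira} and \cite{LL}. We need two quantitative forms of it. The first makes any frame admissible, at the cost of a controlled delay.

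\begin{lemm}\label{steer}
There is $C_0$ with the following property. For all $x\in X$, $T\ge1$ and $0<\rho\le1/4$, there is $\lambda\in\C$ with $|\lambda-1|\le\rho$ such that $xk_\lambda$ is admissible and
$$
\sigma(xk_\lambda)\le s\big(x,\log(T/\rho)\big)+C_0 .
$$
\end{lemm}

\begin{proof}
There is $C$ such that for all $g_1\in G$ and $\xi\in\partial\HH$, some $\gamma\in\Gamma$ satisfies
$$
d(\gamma g_1o,g_1o)\le C,\qquad g_1^{-1}\gamma\xi\in\{|z|>1\}\cup\{\infty\}.
$$
Indeed, by normality we may move $(g_1,\xi)$ by $\Gamma_0$, and so assume that this pair lies in a fixed compact set. The second condition is open in $(g_1,\xi)$, and holds for some $\gamma$ because $\Gamma\xi$ is dense. Hence finitely many $\gamma$ suffice.

Let $t=\log(T/\rho)$. Choose $g$ with $x=\Gamma g$ and $b_0(ga_to)\le b(ga_to)+1$, and apply the above to $g_1=ga_t$ and $\xi=\omega$. We get $\gamma\omega=g_1n_v^-\infty$ with $|v|<1$. Put $w=e^{-t}v$ and $g'=\gamma^{-1}gn_w^-$. Then $g'a_t=\gamma^{-1}g_1n_v^-$ and $g'\infty=\omega$. So $xn_w^-=\Gamma g'$ is admissible, and
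$$
\sigma(xn_w^-)\le b_0(g'o)=t+b_0(g'a_to)\le t+b_0(g_1o)+C+1\le s(x,t)+C+2 .
$$
As $|wT|\le\rho\le1/4$, the number $\lambda=(1-wT)^{-1/2}$ satisfies $|\lambda-1|\le\rho$. Since $k_\lambda=n_w^-q(\lambda,0)$, we conclude by (\ref{delay}) with $\beta=0$.
\end{proof}

The second form places a copy of one frame far along the horosphere of another, almost in the direction of $U$. Put $c_1=c_0/2$, with $c_0$ as in Fact \ref{dense}.

\begin{lemm}\label{link}
Let $x$ and $y$ be admissible and let $0<\eps<1/2$. For every large $T_0$ there is a matrix $h=(h_{ij})$ of determinant $1$ with $xh=y$ and
$$
h_{11},h_{22}=O(T_0^\eps),\qquad h_{12}=T_0\big(1+O(T_0^{-c_1\eps})\big).
$$
The implied constants do not depend on $T_0$.
\end{lemm}

\begin{proof}
Write $x=\Gamma g$ and $y=xp$, where $p\in P$ has first row $(p_1,p_2)$. Fix a matrix $\gamma_0$ representing a nontrivial element of $\Gamma$. If $g_2$ has second column $v$, the upper right entry of $g_2^{-1}\gamma_0g_2$ is $Q(v)=\det(\gamma_0v,v)$. The complex quadratic form $Q$ is nonzero, so we can fix $g_2$ for which this entry equals $p_1$.

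Let $t=\log T_0$, and apply Fact \ref{dense} to $g_1=ga_t$, $g_2$ and $r=T_0^{\eps/2}$. We get $\gamma_1g_1=g_2g_3n^-_{-w}$. This matrix has norm $O(r)$, and its second column is within $O(r^{-c_0})$ of that of $g_2$, up to sign. The element $\gamma=\gamma_1^{-1}\gamma_0\gamma_1$ lies in $\Gamma$. The matrix $\gamma'=g_1^{-1}\gamma g_1$ has norm $O(T_0^\eps)$, and $\gamma'_{12}=p_1+O(T_0^{-c_1\eps})$.

Take $h=g^{-1}\gamma gp=a_t\gamma'a_{-t}p$. Then $xh=y$, and
$$
h_{11}=\gamma'_{11}p_1,\qquad h_{12}=\gamma'_{11}p_2+T_0\gamma'_{12}/p_1,\qquad h_{22}=\gamma'_{21}p_2/T_0+\gamma'_{22}/p_1 .
$$
The estimates follow.
\end{proof}

\subsection*{The gluing property}

\begin{prop}\label{glue}
Let $x$ and $y$ be good, let $R>0$, and let $J$ be independent. There are $W>0$, good frames $\hat x_j\notin J$ and times $T_j\to+\infty$ such that $J\cup\{\hat x_j\}$ is independent,
$$
\hat x_j\to x,\qquad\hat x_ju_{T_j}\to y,
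$$
and $\hat x_ju_t\in K_R$ implies $|t|\le W$ or $|t-T_j|\le W$.
\end{prop}

\begin{proof}
Lemma \ref{link} provides a family of orbits, with one complex parameter, which go from near $x$ to near $y$ in a time $T$. We must remove their unwanted visits to $K_R$. Within time $T^{0.9}$ of $0$ or of $T$, this is done by the goodness of $x$ and $y$. Up to time $T^{1.2}$, it is done by the choice of the parameter. Beyond that time, a very small rotation is enough.

Fix $0<\eps\le\delta\le1/100$, choosing $\delta$ first, such that
\begin{equation}\label{constants}
14\,\delta\,\kappa(1/100)\le1/100,\qquad7\,\eps\,\kappa(\delta/4)\le\delta/2,
\end{equation}
and put $\eps'=c_1\eps$. We construct one frame $\hat x$ and one time $T$ for each large $T_0$. Implied constants may depend on $x,y,R$, but not on $T_0$.

\medskip
$\bullet$ {\em A family of connecting orbits.} Take $h$ from Lemma \ref{link}, and put $T=|h_{12}|\sim T_0$. Let $\alpha_0=1+O(T^{-\eps'})$ be a square root of $h_{12}/T$. For $\lambda\in\C^*$, put
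$$
\alpha=\alpha_0\lambda,\qquad\alpha'=\alpha_0/\lambda,\qquad
\beta=\frac{h_{22}\alpha-\alpha'}{h_{12}},\qquad\beta'=\frac{\alpha-h_{11}\alpha'}{h_{12}},
$$
and $x(\lambda)=x\,q(\alpha,\beta)$. Using $\alpha\alpha'T=h_{12}$ and $\det h=1$, one checks that
$$
q(\alpha,\beta)\,u_T=\begin{pmatrix}\alpha&h_{12}/\alpha'\\ \beta&h_{22}/\alpha'\end{pmatrix}=h\,q(\alpha',\beta'),
$$
and that $x(\lambda)=x(1)k_\lambda$. Consequently, whenever $\lambda=1+O(T^{-\eps})$,
\begin{equation}\label{ends}
\begin{gathered}
x(\lambda)=x\,q(\alpha,\beta),\qquad x(\lambda)u_T=y\,q(\alpha',\beta'),\\
\alpha,\alpha'=1+O(T^{-\eps'}),\qquad\beta,\beta'=O(T^{\eps-1}).
\end{gathered}
\end{equation}

\medskip
$\bullet$ {\em A frame with a sparse horosphere.} By (\ref{delay}) and (\ref{ends}), we have $s(x(1),(1-2\eps)\log T)\le\sigma(x)+O(1)$. Hence $s(x(1),(1+\eps)\log T)\le6\eps\log T+O(1)$. Lemma \ref{steer} with $\rho=T^{-\eps}$ gives an admissible frame $x_1=x(\lambda_1)$ with
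$$
|\lambda_1-1|\le T^{-\eps},\qquad\sigma(x_1)\le7\eps\log T .
$$
Let
$$
\Omega=\{z\in\C,\ T^{0.8}\le|z|\le T^{1.3},\ |z-T|\ge T^{0.8}\}.
$$
By Lemma \ref{cover} with exponent $\delta/4$ and by (\ref{constants}), the set $\RR_{R+1}(x_1)\cap\Omega$ is covered by at most $T^\delta$ unit discs.

\medskip
$\bullet$ {\em Choice of the parameter.} Put $\Theta(z)=\arg\frac{z}{T-z}\in\R/\pi\Z$. The level sets of $\Theta$ are the circles through $0$ and $T$. On a unit disc meeting $\Omega$, this function varies by $O(T^{-0.8})$. So the $T^{-1/2-2\delta}$-neighbourhood of $\Theta(\RR_{R+1}(x_1)\cap\Omega)$ has measure $O(T^{-1/2-\delta})$. We can therefore choose $\psi\in[0,T^{-1/2}]$ such that
\begin{equation}\label{avoid}
\dist(\Theta(z),\psi)\ge T^{-1/2-2\delta}\qquad\text{for all }z\in\RR_{R+1}(x_1)\cap\Omega .
\end{equation}

The lower left entry of $k_{e^{i\psi/2}}$ has modulus at most $T^{-3/2}$. By (\ref{delay}), $s(x_1k_{e^{i\psi/2}},\frac32\log T)\le\sigma(x_1)+O(1)$. Apply Lemma \ref{steer} to $x_1k_{e^{i\psi/2}}$ with $\rho=T^{-1/2-3\delta}$. We get an admissible frame $x_2=x_1k_{\lambda_2}$ with
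\begin{equation}\label{second}
\lambda_2^2=e^{i\psi}+O(T^{-1/2-3\delta}),\qquad
\sigma(x_2)\le(7\eps+6\delta)\log T+O(1)\le14\,\delta\log T .
\end{equation}
Note that $x_2=x(\lambda_1\lambda_2)$, so that (\ref{ends}) applies to $x_2$.

\medskip
$\bullet$ {\em The last rotation.} Let $r\ge T^{1.2}$. By Lemma \ref{cover} with exponent $1/100$, (\ref{constants}) and (\ref{second}), the set $\RR_R(x_2)\cap\{r\le|z|\le2r\}$ is covered by $O(r^{1/50})$ unit discs. The angles $\theta\in[0,\pi]$ for which the line $e^{i\theta}\R$ meets it form a set of measure $O(r^{-49/50})$. Summing over $r=2^jT^{1.2}$, $j\ge0$, gives $O(T^{-1.176})$. So a set of positive measure of angles $\theta\in[0,T^{-1.1}]$ satisfies
\begin{equation}\label{far}
e^{i\theta}t\notin\RR_R(x_2)\qquad\text{for all real }t\text{ with }|t|\ge T^{1.2}.
\end{equation}
By Lemma \ref{generic}, we can choose one of them so that $\hat x=x_2m_\theta$ is good and not in $J$, and $J\cup\{\hat x\}$ is independent.

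By (\ref{ends}), as $T_0\to\infty$,
$$
\hat x=x\,q(\alpha,\beta)m_\theta\to x,\qquad
\hat xu_T=y\,q(\alpha',\beta')\,n_{(e^{i\theta}-1)T}\,m_\theta\to y .
$$

\medskip
$\bullet$ {\em There is no other visit.} Suppose that $\hat xu_t\in K_R$, that is, $z=e^{i\theta}t\in\RR_R(x_2)$. By (\ref{far}), $|t|<T^{1.2}$. In particular $|z-t|\le T^{0.1}$.

Assume first that $|t|\ge T^{0.9}$ and $|t-T|\ge T^{0.9}$. Then $\Theta(z)=O(T^{-0.8})$. Apply (\ref{commute}) to $k_{\lambda_2}n_z$. Since $(\lambda_2^2-1)z/T=O(T^{-0.3})$, the lower triangular factor on the right of (\ref{commute}) is close to $e$. Hence $z'\in\RR_{R+1}(x_1)$. By (\ref{commute}) and (\ref{pencil}), $|z'|\sim|t|$ and $|T-z'|\sim|T-t|$, so $z'\in\Omega$. Moreover, by (\ref{pencil}) and (\ref{second}),
$$
\Theta(z')=\arg\lambda_2^2+\Theta(z)=\psi+O(T^{-1/2-3\delta}).
$$
This contradicts (\ref{avoid}).

Assume next that $|t|<T^{0.9}$. Write $x_2=x\,q(\alpha,\beta)$ as in (\ref{ends}), and apply (\ref{commute}) to $q(\alpha,\beta)n_z$. Now $\alpha\beta z=O(T^{\eps-0.1})$. So $z'\in\RR_{R+1}(x)$ and $z'=t\,(1+O(T^{-\eps'}))$. As $|z'|\le2T^{0.9}$, we get for large $T$
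$$
|\im z'|=O(T^{-\eps'}|z'|)\le|z'|^{1-\eps'}.
$$
Since $x$ is good, $|z'|$ is bounded independently of $T$, and so is $|t|$.

Assume finally that $1\le|t-T|<T^{0.9}$. Then $z-T=(t-T)(1+O(T^{-0.1}))$ and $x_2n_z=y\,q(\alpha',\beta')\,n_{z-T}$. The previous argument, with $y$ in place of $x$, bounds $|t-T|$ independently of $T$. This proves the proposition.
\end{proof}

\begin{coro}\label{many}
Let $k\ge2$, and let $x_1,\dots,x_k$ be good frames, not necessarily distinct. Let $R,W>0$ be such that $x_lu_t\notin K_R$ for all $l$ and all $|t|\ge W$. Let $\rho,\Delta>0$, and let $J$ be independent. There are a good frame $\hat x\notin J$, with $J\cup\{\hat x\}$ independent, and times $0=T_1<\dots<T_k$ with gaps at least $\Delta$, such that
\begin{enumerate}
\item $d(\hat xu_{T_l},x_l)<\rho$ for every $l$;
\item $\hat xu_t\notin K_R$ whenever $\dist(t,\{T_1,\dots,T_k\})\ge W$.
\end{enumerate}
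\end{coro}

\begin{proof}
We argue by induction. For $k=1$, the frame $x_1$ satisfies 1 and 2. Suppose that a good frame $x'$ satisfies them for $x_1,\dots,x_{k-1}$. Apply Proposition \ref{glue} to $x'$ and $x_k$, and call $W'$ the resulting constant. The sets
$$
\{x'u_t,\ |t|\le W',\ \dist(t,\{T_1,\dots,T_{k-1}\})\ge W\},\qquad\{x_ku_t,\ W\le|t|\le W'\}
$$
are compact and disjoint from $K_R$. This persists when $x'$ and $x_k$ are slightly moved, and condition 1 is open. So $\hat x_j$ is suitable for large $j$, with $T_k$ the corresponding time.
\end{proof}

\section{Proof of Theorem \ref{general}}\label{stacking}

We imitate the classical cutting and stacking construction. Each tower is represented by a good orbit with finitely many marked points, and towers are stacked by means of Corollary \ref{many}.

By Herman, Putnam and Skau \cite[Theorem 4.2]{HPS}, there are finite partitions of $Y$ into nonempty clopen sets
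$$
\PP_n=\{S^jB_{n,i},\ i\in I_n,\ 0\le j<h_{n,i}\},\qquad\PP_0=\{Y\},
$$
with the following properties. Each one refines the previous one, their meshes tend to $0$, and the bases $B_n=\bigcup_iB_{n,i}$ decrease to $\{Sy_*\}$. The union of the top floors of $\PP_n$ is $S^{-1}B_n$, and these sets decrease to $\{y_*\}$. Each tower of $\PP_{n+1}$ runs, from bottom to top, through a sequence $i_1,\dots,i_k$ of whole towers of $\PP_n$. As $S$ has no periodic point, $\min_ih_{n,i}\to\infty$. After passing to a subsequence, we may thus assume that always $k\ge2$.

\medskip
$\bullet$ {\em The inductive data.} At stage $n$, we shall have distinct good frames $x_{n,i}$, $i\in I_n$, forming an independent set. We shall also have {\em marked times} $0=t_{n,i,0}<\dots<t_{n,i,h_{n,i}-1}$, with gaps at least $1$. For $y\in S^jB_{n,i}$, put
$$
\Psi_n(y)=x_{n,i}u_{t_{n,i,j}},\qquad\TT_n(y)=\{t_{n,i,j'}-t_{n,i,j},\ 0\le j'<h_{n,i}\}.
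$$
Finally we shall have positive numbers $W_1,\dots,W_n$ such that, for $1\le r\le n$ and $y\in Y$,
\begin{equation}\label{proper}
\dist(t,\TT_n(y))\ge W_r\quad\Longrightarrow\quad\Psi_n(y)u_t\notin K_r .
\end{equation}
At stage $0$ we take one frame given by Lemma \ref{generic}.

\medskip
$\bullet$ {\em The precision at stage $n$.} Write $\EE\setminus U$ as an increasing union of compact sets $\EE_n$. Let $y\in S^jB_{n,i}$ and $y'\in S^{j'}B_{n,i'}$. We have $U\EE U=\EE$. By independence, if $\Psi_n(y)g=\Psi_n(y')$ with $g\in\EE$, then $i=i'$ and $g=u_t$ with $t=t_{n,i,j'}-t_{n,i,j}$.

Put $\eps_0=1$. For $n\ge1$, by compactness, we can choose $0<\eps_n\le\eps_{n-1}/2$ so small that
\begin{equation}\label{dimension}
\#\PP_n\cdot\eps_n^{1/n}\le1/n,
\end{equation}
and that for all $y,y'$ as above and all $x,x'$ within $2\eps_n$ of $\Psi_n(y),\Psi_n(y')$ respectively,
\begin{itemize}
\item[(a)] $xg\ne x'$ for every $g\in\EE_n$;
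\item[(b)] if $xu_t=x'$ and $|t|\le n$, then $i=i'$ and $|t-(t_{n,i,j'}-t_{n,i,j})|<1/n$.
\end{itemize}

\medskip
$\bullet$ {\em From $n$ to $n+1$.} The $x_{n,i}$ are good, so there is $W_{n+1}$ such that $x_{n,i}u_t\notin K_{n+1}$ for all $i$ and all $|t|\ge W_{n+1}$. We treat the towers of $\PP_{n+1}$ one after the other. Suppose that the tower $i$ runs through $i_1,\dots,i_k$. Apply Corollary \ref{many} to $x_{n,i_1},\dots,x_{n,i_k}$, with $R=n+1$ and $W=W_{n+1}$. For $\Delta$ take $1$ plus the largest marked time of stage $n$, and for $J$ the set of frames of stage $n+1$ already built. Let $x_{n+1,i}$ be the resulting frame. Its marked times are the numbers $T_l+t_{n,i_l,j}$, in increasing order.

Then $\TT_n(y)\subset\TT_{n+1}(y)$. If $\rho$ is small enough, we also have $d(\Psi_{n+1}(y),\Psi_n(y))\le\eps_n$ for all $y$.

Since the $T_l$ are marked, (\ref{proper}) holds at stage $n+1$ for $r=n+1$. Let $r\le n$. The orbit of $x_{n+1,i}$ can visit $K_r$ only at times $T_l+t$ with $|t|\le W_{n+1}$. If such a time is at distance at least $W_r$ from the marked times of $x_{n+1,i}$, then $t$ is at distance at least $W_r$ from those of $x_{n,i_l}$. These $t$ form a compact set, independent of $\rho$, on which $x_{n,i_l}u_t\notin K_r$. So for small $\rho$, (\ref{proper}) holds at stage $n+1$ for every $r\le n+1$.

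\medskip
$\bullet$ {\em The limit and its return map.} The maps $\Psi_n$ are locally constant. They converge uniformly to a continuous map $\Psi$, with $d(\Psi(y),\Psi_n(y))\le2\eps_n$. Put $\TT(y)=\bigcup_n\TT_n(y)$.

Suppose that $y\in S^jB_{n,i}$ and $0\le j+k<h_{n,i}$. The number $\tau_k(y)=t_{n,i,j+k}-t_{n,i,j}$ is then defined at all later stages, and keeps the same value. Passing to the limit gives
\begin{equation}\label{return}
\Psi(y)u_{\tau_k(y)}=\Psi(S^ky).
\end{equation}
Conversely, suppose that $\Psi(y)u_t=\Psi(y')$. By (b), for all large $n$ the points $y$ and $y'$ lie in the same tower of $\PP_n$, on floors $j$ and $j+k_n$, and $|t-\tau_{k_n}(y)|<1/n$. The gaps being at least $1$, we have $|k_n|\le|t|+1$. So $k_n$ takes some value $k$ infinitely often. As the meshes tend to $0$, we get $y'=S^ky$ and $t=\tau_k(y)$.

The case $t=0$ shows that $\Psi$ is injective, hence an embedding. We also see that $\TT(y)$ is exactly the set of times at which the orbit of $\Psi(y)$ meets $\Psi(Y)$. If $y\ne y_*$, then $y$ is not on a top floor for large $n$. The first return time is then $\tau(y)=\tau_1(y)\ge1$, and the first return is $\Psi(Sy)$. The point $y_*$ is always on a top floor, so $\TT(y_*)\subset(-\infty,0]$.

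\medskip
$\bullet$ {\em The set $Z$.} If $\Psi(y)u_t\in K_r$, with $r\ge1$ an integer, then $\Psi_n(y)u_t\in K_{r+1}$ for large $n$. By (\ref{proper}), $\dist(t,\TT(y))<W_{r+1}$. It follows that the positive half-orbit of $\Psi(y_*)$ tends to infinity, which completes assertion 1. Together with (\ref{return}), it also gives
\begin{equation}\label{closed}
Z\cap K_r\subset\{\Psi(y)u_t,\ y\in Y,\ |t|\le W_{r+1}\}.
\end{equation}
The right-hand side is a compact subset of $Z$, so $Z$ is closed.

The set $\Psi(Y)$ is covered by $\#\PP_n$ balls of radius $2\eps_n$. Hence the right-hand side of (\ref{closed}) is covered by $O(\#\PP_n/\eps_n)$ balls of radius $O(\eps_n)$, with constants depending on $r$. By (\ref{dimension}), its Hausdorff dimension is at most $1$. As $Z$ contains an orbit, its dimension is $1$.

An $S$-orbit passes at most once through $y_*$. So the $U$-orbit of $\Psi(y)$ contains $\Psi(S^ky)$ for all $k\ge0$, or for all $k\le0$. Half-orbits of $S$ are dense in $Y$, so this $U$-orbit is dense in $Z$. This proves assertion 2.

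Finally, (a) shows that $\Psi(Y)g\cap\Psi(Y)=\emptyset$ for $g\in\EE\setminus U$. The set $\EE\setminus U$ is invariant under multiplication by $U$ on both sides, and assertion 3 follows. \hfill$\square$

\section{Back to invariant measures}

We keep the notation of Section \ref{stacking}. Let $Y'$ be the complement in $Y$ of the $S$-orbit of $y_*$. The return time $\tau$ is finite and locally constant on $Y'$. The map $(y,t)\mapsto\Psi(y)u_t$ is a Borel bijection from $\{(y,t),\ y\in Y',\ 0\le t<\tau(y)\}$ onto
$$
Z'=Z\setminus\big(\Psi(y_*)U\cup\Psi(Sy_*)U\big).
$$
It conjugates the special flow over $S$ with roof $\tau$ to the unipotent flow. A finite $S$-invariant measure $\nu$ has no atom, so it is carried by $Y'$. Let $\mu_\nu$ be the image of $\nu\otimes dt$ in $X$.

\begin{prop}\label{correspondence}
The map $\nu\mapsto\mu_\nu$ is a linear bijection from the cone of finite $S$-invariant measures on $Y$ onto the cone of $U$-invariant Radon measures carried by $Z$. Each $\mu_\nu$ is conservative, and it is ergodic if and only if $\nu$ is.
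\end{prop}

\begin{proof}
The set $\{\Psi(y)u_t,\ y\in Y,\ 0\le t<1\}$ has $\mu_\nu$-measure $\nu(Y)$. By (\ref{closed}), finitely many of its $U$-translates cover $Z\cap K_r$. So $\mu_\nu$ is Radon.

Conversely, let $\mu$ be an invariant Radon measure on $Z$. Each of the two orbits of $Z\setminus Z'$ spends an infinite time in the relatively compact set above, and therefore has measure zero. Thus $\mu$ is an invariant measure of the special flow. It is of the form $\nu\otimes dt$ with $\nu$ invariant under $S$, and $\nu(Y)$ is finite because $\mu$ is Radon. The last assertion holds for every special flow over a finite measure preserving automorphism.
\end{proof}

It remains to prove Theorem \ref{measure}.

\begin{proof}
By the Jewett--Krieger theorem \cite{Jewett,Krieger}, any ergodic automorphism of a nonatomic standard probability space is isomorphic to a minimal, uniquely ergodic homeomorphism $S$ of a Cantor set, with its invariant probability measure $\nu$. Apply Theorem \ref{general} to $S$, and let $\mu=\mu_\nu$. This is a conservative ergodic Radon measure, and the flow is a special flow over $S$. By minimality, the support of $\mu$ is $Z$. This gives assertion 1.

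An element preserving the class of $\mu$ belongs to the closed group $G_Z=\{g,\ Zg=Z\}$, which contains $U$. Stabilizers of points of $X$ are discrete and $Z$ has dimension $1$, so $G_Z$ has dimension $1$. Its identity component is therefore $U$, and $G_Z\subset\NN$. By assertion 1, $G_Z=U$. This gives assertion 2.

Since $\nu$ has no atom, every $U$-orbit has measure zero. By the classification of the real subalgebras of $\mathfrak{sl}_2(\C)$, a proper closed connected subgroup $L\supset U$ is contained in $P$, or equals $n_z\PSL_2(\R)n_{-z}$ for some $z\in\C$. In the second case $L\subset\EE$. By Theorem \ref{general}, $xL\cap Z$ is then empty or a single $U$-orbit, so $\mu(xL)=0$.

For the first case, we show that $\mu(xP)=0$. The stabilizer of $x$ in $P$ is discrete, and its nontrivial elements are loxodromic. So it is trivial or infinite cyclic. Let $C\subset P$ be compact, and suppose that $xpu_t=xp'$ with $p,p'\in C$. Then $pu_tp'^{-1}$ lies in this stabilizer and has bounded diagonal entries. It thus belongs to a finite set, and $|t|$ is bounded in terms of $x$ and $C$. So no point of $xC$ returns to $xC$ at arbitrarily large times. As $\mu$ is conservative, $\mu(xC)=0$. This gives assertion 3.
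\end{proof}

\begin{rema}\rm
The theorems also apply when only a finite index subgroup of $\Gamma_0/\Gamma$ maps onto $\Z$, since $\Gamma_0$ may be replaced by the preimage of that subgroup. They therefore hold for all infinite deck groups which are virtually solvable or virtually free. Our argument does not treat the remaining infinite deck groups, for which we have no substitute for Lemma \ref{cover}.
\end{rema}

\end{document}
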